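\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gmn}{\mathbb{G}_{\mathrm{m}}^{n}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Pre}{Pre}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Dynamical Unlikely Intersections on Curves]{Dynamical Unlikely Intersections on Curves: Zilber--Pink and Bounded Height Theorems for Preperiodic Subvarieties}
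\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational map is disintegrated if it is not conjugate to a power map, a signed Chebyshev polynomial or a Latt\`es map. Let $f_1,\ldots,f_n\in\Qbar(z)$ be disintegrated maps of degree $d$, acting coordinate-wise on $(\bP^1)^n$, and let $X$ be a curve lying in no proper preperiodic subvariety. Suppose that $d$ is a prime power, that each $f_i$ reduces to a power map or a Chebyshev polynomial at some prime, and that its periodic critical points are totally invariant. We prove that only finitely many points of $X$ lie on preperiodic subvarieties of codimension $2$; this is the dynamical Zilber--Pink conjecture for $X$. If no coordinate is constant on $X$, we also prove that the points of $X$ on preperiodic hypersurfaces have bounded height, as asked by Ghioca and Nguyen. The hypotheses hold for all quadratic polynomials over $\Q$ with infinite critical orbit. For arbitrary disintegrated maps of degree $d$, we deduce both statements from Vojta's conjecture for algebraic points on curves.
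\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We regard $\Qbar$ as a subfield of $\C$, and varieties are defined over $\Qbar$ unless we say otherwise. We write $f^m$ for the $m$-th iterate of a map $f$, $h$ for the absolute logarithmic Weil height, and $\hhat_f$ for the canonical height of a rational map $f$. A subset of $(\bP^1)^n(\Qbar)$ has bounded height if $h$ is bounded on each coordinate.

The model for this paper is the following pair of results on curves in tori, from \cite{BMZ} and \cite{Maurin}.

\begin{theorem}\label{thm:classical}
Let $X\subset\Gmn$ be an irreducible curve.
\begin{itemize}
\item[(a)] {\rm (Bombieri--Masser--Zannier)} If $X$ lies in no translate of a proper subtorus, then the points of $X$ lying in proper algebraic subgroups have bounded height.
\item[(b)] {\rm (Maurin)} If $X$ lies in no proper algebraic subgroup, then only finitely many points of $X$ lie in algebraic subgroups of codimension $2$.
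\end{itemize}
\end{theorem}

Let $C_d$ be the Chebyshev polynomial, so that $C_d(z+z^{-1})=z^d+z^{-d}$. A rational map of degree $d\geq2$ is \emph{disintegrated} if it is not conjugate to $z^{\pm d}$, to $\pm C_d$ or to a Latt\`es map. Let $n\geq 2$, let $f_1,\ldots,f_n\in\Qbar(z)$ be disintegrated of degree $d$, and put $\varphi=f_1\times\ldots\times f_n$. An irreducible subvariety $V\subseteq(\bP^1)^n$ is \emph{periodic} if $\varphi^m(V)=V$ for some $m>0$, and \emph{preperiodic} if some $\varphi^k(V)$ is periodic. Preperiodic subvarieties play the role of the components of algebraic subgroups. We let $\Pre^{[r]}$ be the union of those of codimension $r$.

Much is known about intersections with \emph{periodic} subvarieties. For polynomials, Nguyen \cite{Nguyen} proved a bounded height theorem for curves, and Ghioca and Nguyen \cite{GN16} extended it to all dimensions. In \cite{GN18} they proved a periodic Zilber--Pink statement in dimension $1$ and in codimension $2$, using the dynamical Manin--Mumford and Bogomolov theorems of Ghioca, Nguyen and Ye \cite{GNY18,GNY19}. The preperiodic bounded height problem is raised in \cite[Questions~1.6 and~7.3]{GN16}, and the preperiodic Zilber--Pink problem in the introduction to that paper. The latter contains, already for curves, the analogue for grand orbits of Lang's conjecture on groups of finite rank. This analogue was proposed by Schmidt \cite{Schmidt}, who proved cases of it for polynomials.

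The difficulty in the preperiodic problem comes from the curves $f^a(x)=f^a(y)$. On them $x$ and $y$ have the same canonical height, which need not be small. So one can use neither a comparison of heights nor the equidistribution of small points. In a torus such an equation says that $x/y$ is a root of unity, but for a disintegrated map there is no counterpart of $x/y$. We overcome this difficulty for the following maps.

\begin{definition}\label{def:admissible}
A disintegrated map $f\in\Qbar(z)$ of degree $d$ is admissible if:
\begin{itemize}
\item[(i)] $d$ is a prime power;
\item[(ii)] at some finite place, a conjugate of $f$ has good reduction equal to $z^d$ or to $C_d$;
\item[(iii)] every periodic critical point $c$ of $f$ is totally invariant, that is, $f^{-1}(c)=\{c\}$.
\end{itemize}
\end{definition}

The place in (ii) may have any residue characteristic, and it may differ from one $f_i$ to another. Our first main result is the dynamical analogue of Maurin's theorem.

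\begin{theorem}\label{thm:ZP}
Let $f_1,\ldots,f_n$ be admissible maps of degree $d$, and let $X\subset(\bP^1)^n$ be an irreducible curve contained in no proper preperiodic subvariety. Then $X\cap\Pre^{[2]}$ is finite.
\end{theorem}

The second is the analogue of the theorem of Bombieri, Masser and Zannier. Its hypothesis on $X$ says that $X$ is not pre-anomalous in the sense of \cite{GN16}.

\begin{theorem}\label{thm:BH}
In the situation of Theorem~\ref{thm:ZP}, suppose that no coordinate is constant on $X$. Then $X\cap\Pre^{[1]}$ has bounded height.
\end{theorem}

In every prime power degree, a positive proportion of the rational maps over $\Q$ are admissible (Example~\ref{ex:density}). For quadratic polynomials, Example~\ref{ex:quadratic} gives the following.

\begin{cor}\label{cor:quadratic}
Theorems~\ref{thm:ZP} and~\ref{thm:BH} hold for $f_i(z)=z^2+c_i$ whenever $c_1,\ldots,c_n\in\Q\setminus\{0,-1,-2\}$.
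\end{cor}

Recall that $x$ and $y$ are in the same \emph{grand orbit} of $f$ if $f^a(x)=f^b(y)$ for some $a,b\geq0$. We obtain the analogue of Lang's conjecture for two maps and any finite number of grand orbits.

\begin{cor}\label{cor:Lang}
Let $f,g$ be admissible maps of degree $d$, and let $A,A'\subset\bP^1(\Qbar)$ be finite unions of grand orbits of $f$ and $g$ respectively. An irreducible curve in $(\bP^1)^2$ containing infinitely many points of $A\times A'$ is vertical, horizontal, or preperiodic under $f\times g$.
\end{cor}

Admissibility is used only to prove one lower bound for degrees. We do not know how to prove that bound in general, even for $z^2-1$. It follows, however, from a weak form of Vojta's conjecture \cite{Vojta} for algebraic points of unrestricted degree. Here $\rd$ denotes the root discriminant.

\begin{conjecture}\label{conj:Vojta}
Let $W$ be a smooth projective curve of genus at least $2$ over a number field $K$, and let $h_W$ be an ample height. There is a constant $C$ such that $h_W(P)\leq C(1+\log\rd K(P))$ for all $P\in W(\Qbar)$.
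\end{conjecture}

\begin{theorem}\label{thm:general}
Conjecture~\ref{conj:Vojta} implies Theorems~\ref{thm:ZP} and~\ref{thm:BH} for all disintegrated $f_1,\ldots,f_n\in\Qbar(z)$ of a common degree $d\geq2$.
\end{theorem}

As in the work of Habegger and Pila \cite{HP} on products of modular curves, we play a lower bound for Galois orbits against an upper bound. The lower bound says that two points whose orbits first meet at time $a$ generate a field of degree $\gg d^a$. It is a sharp form, for admissible maps, of the cancellation theorem of Bell, Matsuzawa and Satriano \cite{BMS}. The idea of deducing bounded height from a degree bound of this strength is taken from \cite{DGKNTY}. For the upper bound, the usual o-minimal counting is not available near Julia sets. We replace it by the following dichotomy for the equilibrium measures $\mu_f$.

\begin{theorem}\label{thm:singular}
Let $f,g\in\C(z)$ be disintegrated of degree $d$, and let $W\subset(\bP^1)^2$ be an irreducible complex curve on which both coordinates $x,y$ are non-constant. The measures $x^*\mu_f$ and $y^*\mu_g$ on the normalization of $W$ are proportional if $W$ is preperiodic under $f\times g$, and mutually singular otherwise.
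\end{theorem}

Rigidity results in which the two measures are assumed proportional, or locally comparable, appear in \cite{GNY19,DFG,JX1}. Like them, Theorem~\ref{thm:singular} rests on Levin's theorem on symmetries of Julia sets \cite{Levin}.

Section~\ref{sec:measure} contains the proof of Theorem~\ref{thm:singular}. In Section~\ref{sec:structure} we reduce preperiodic relations to grand orbit relations. The lower bound for degrees is in Section~\ref{sec:degree}, and the distribution of the solutions of $f^a(x)=f^a(y)$ on a curve is studied in Section~\ref{sec:collisions}. The two main theorems are proved in Sections~\ref{sec:BH} and~\ref{sec:ZP}, and Theorem~\ref{thm:general} in Section~\ref{sec:general}.

\section{Properties of the equilibrium measure}\label{sec:measure}

In this section $f,g\in\C(z)$ are disintegrated of degree $d$, and $\mu=\mu_f$. The Laplacian is normalized by $\Delta\log|z|=\delta_0$. We write $B(z,r)$ for an open disc and $\|\cdot\|$ for total variation.

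The probability measure $\mu$ has continuous local potentials, hence no atoms. Its support is the Julia set $J_f$, and $f^*\mu=d\mu$. For a holomorphic map $u$, the measure $u^*\mu$ is defined by pulling back local potentials. If $u_k\to u$ locally uniformly, then $u_k^*\mu\to u^*\mu$ weakly. We use the following case of \cite[Theorem~1]{Levin}; see also \cite[Section~2]{DFG}.

\begin{theorem}[Levin]\label{thm:Levin}
Let $B$ be a disc centered on $J_f$. If holomorphic maps $s_k:B\to\bP^1$ with $s_k^*\mu=\mu$ converge locally uniformly to a non-constant map, then the set $\{s_k\}$ is finite.
\end{theorem}

For $\Lambda\geq1$, let $\cF_f(\Lambda)$ be the set of holomorphic maps $\Phi:B(0,2)\to\bP^1$ with
$$\|\Phi^*\mu\|\leq\tfrac12\qquad\text{and}\qquad\Phi^*\mu\bigl(\overline{B(0,1)}\bigr)\geq\tfrac1{2d\Lambda}.$$
Suppose that $u:B(0,2)\to\bP^1$ is holomorphic and $0<\|u^*\mu\|\leq\min\{\frac12,\Lambda u^*\mu(B(0,1))\}$. There is a unique $m\geq0$ with $\frac1{2d}<d^m\|u^*\mu\|\leq\frac12$, and then $f^m\circ u\in\cF_f(\Lambda)$. We call $f^m\circ u$ the \emph{rescaling} of $u$.

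\begin{lemma}\label{lem:compact}
\begin{itemize}
\item[(a)] $\cF_f(\Lambda)$ is compact and contains no constant map.
\item[(b)] There do not exist $\Phi_k\in\cF_f(\Lambda)$ and non-zero $\epsilon_k\to0$ such that $\Phi_k(\cdot+\epsilon_k)^*\mu=\Phi_k^*\mu$ on $B(0,3/2)$.
\end{itemize}
\end{lemma}
\begin{proof}
Each $\Phi\in\cF_f(\Lambda)$ omits a set of $\mu$-measure at least $1/2$. As $\mu$ has no atoms, this set contains three points whose mutual distances are bounded below independently of $\Phi$. So $\cF_f(\Lambda)$ is normal by Montel's theorem. Its defining inequalities pass to limits and exclude constants. This proves (a).

For (b), we may assume $\Phi_k\to\Phi$. Choose $w_0\in B(0,3/2)\cap\supp\Phi^*\mu$ at which $\Phi$ is locally injective. On a small disc about $\Phi(w_0)$, the maps $\Phi_k\circ(\Phi_k^{-1}+\epsilon_k)$ preserve $\mu$, differ from the identity and converge to it. This contradicts Theorem~\ref{thm:Levin}.
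\end{proof}

We now strengthen Levin's theorem by allowing an error that is small in total variation. Approximate symmetries are also studied in \cite[Section~7]{JX2} and \cite[Section~6]{Mixed}; the latter, too, magnifies $s-\mathrm{id}$ before applying Levin's theorem.

\begin{proposition}\label{prop:TV}
Let $B$ be a disc centered on $J_f$, and let $s_k:B\to\bP^1$ be holomorphic maps converging locally uniformly to the identity. If $\|s_k^*\mu-\mu\|\to0$ on $B$, then $s_k$ is the identity for all large $k$.
\end{proposition}
\begin{proof}
After conjugating $f$ and shrinking $B$, we may assume that $B\subset\C$ and that $e_k(z):=s_k(z)-z$ and $e_k'(z)$ tend to $0$ uniformly on $B$. Suppose, after passing to a subsequence, that no $e_k$ vanishes identically. Let $B'$ be a smaller concentric disc, fix $L\geq10$, and put $\tau(z)=L|e_k(z)|$. For large $k$, the function $\tau$ is $\frac1{100}$-Lipschitz and $B(z,2\tau(z))\subset B$ for $z\in B'$. It has finitely many zeros in $B'$.

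There is an absolute constant $A$ such that every finite measure $\lambda$ on $B$ satisfies
\begin{equation}\label{eq:covering}
\int_{B'}\frac{\lambda(B(z,2\tau(z)))}{\mu(B(z,\tau(z)))}\,d\mu(z)\leq A\,\lambda(B).
\end{equation}
Indeed, by Fubini's theorem it suffices to take $\lambda=\delta_w$. If $|z-w|<2\tau(z)$, then $\tau(w)/2\leq\tau(z)\leq2\tau(w)$. So all such $z$ lie in $B(w,4\tau(w))$, which is covered by $A$ squares of diameter less than $\tau(w)/2$. If such a $z$ lies in one of these squares, then $B(z,\tau(z))$ contains the square. Hence each square contributes at most $1$ to the integral.

Put $\eta_k=\|s_k^*\mu-\mu\|+1/k$, and apply \eqref{eq:covering} to $\lambda=\mu+\eta_k^{-1}|s_k^*\mu-\mu|$. We obtain $z_k\in B'\cap J_f$ with $\tau_k:=\tau(z_k)>0$ and
\begin{equation}\label{eq:good point}
\lambda(B(z_k,2\tau_k))\leq\Lambda\,\mu(B(z_k,\tau_k)),\qquad\Lambda:=2A/\mu(B').
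\end{equation}
Note that $\Lambda$ depends on neither $k$ nor $L$.

Let $u_k(w)=z_k+\tau_kw$. Since $\tau_k\to0$, for large $k$ it has a rescaling $\Phi_k=f^{m_k}\circ u_k\in\cF_f(\Lambda)$. Put
$$T_k(w):=u_k^{-1}\circ s_k\circ u_k(w)=w+e_k(z_k+\tau_kw)/\tau_k.$$
Along a subsequence, $\Phi_k$ tends to some $\Phi^{(L)}\in\cF_f(\Lambda)$. Since $e_k'\to0$, we may also assume that $T_k$ tends to the translation by some $\epsilon_L$ with $|\epsilon_L|=1/L$. On $B(0,3/2)$ we have
$$(\Phi_k\circ T_k)^*\mu-\Phi_k^*\mu=d^{m_k}u_k^*(s_k^*\mu-\mu),$$
and by \eqref{eq:good point} this has total variation at most $\Lambda\eta_k\to0$. Therefore $\Phi^{(L)}(\cdot+\epsilon_L)^*\mu=(\Phi^{(L)})^*\mu$ on $B(0,3/2)$. Letting $L\to\infty$ contradicts Lemma~\ref{lem:compact}(b).
\end{proof}

\begin{cor}\label{cor:common graph}
Let $u_k,v_k:B(0,2)\to\bP^1$ be holomorphic maps and let $\delta_k>0$. Suppose that $u_k^*\mu_f$ and $v_k^*\mu_g$ have mass in $(0,\frac12]$, and that
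$$\|u_k^*\mu_f\|\leq5\,u_k^*\mu_f(B(0,1)),\qquad\|v_k^*\mu_g-\delta_ku_k^*\mu_f\|=o\bigl(\delta_k\|u_k^*\mu_f\|\bigr).$$
Let $\Phi_k=f^{m_k}\circ u_k$ and $\Psi_k=g^{m_k'}\circ v_k$ be the rescalings. Then, along a subsequence, the images of the maps $(\Phi_k,\Psi_k)$ all contain the graph of one holomorphic map on a disc.
\end{cor}
\begin{proof}
For large $k$ we have $\Phi_k\in\cF_f(5)$ and $\Psi_k\in\cF_g(6)$. We may therefore assume $\Phi_k\to\Phi$, $\Psi_k\to\Psi$ and $\delta_kd^{m_k'-m_k}\to c\in(0,\infty)$. Then $\|\Psi_k^*\mu_g-c\,\Phi_k^*\mu_f\|\to0$, and so $\Psi^*\mu_g=c\,\Phi^*\mu_f$. Choose $w_0$ in the support of this measure at which $\Phi$ and $\Psi$ are locally injective. Near $\Phi(w_0)$, the maps $\sigma_k=\Psi_k\circ\Phi_k^{-1}$ converge to $\sigma=\Psi\circ\Phi^{-1}$. Proposition~\ref{prop:TV} applies to $\sigma^{-1}\circ\sigma_k$ and gives $\sigma_k=\sigma$ for large $k$.
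\end{proof}

We recall Besicovitch's differentiation theorem. Let $\nu,\nu'$ be locally finite measures on a plane domain, and let $\delta$ be the density of the absolutely continuous part of $\nu'$ with respect to $\nu$. Then for $\nu$-almost every $z$,
\begin{equation}\label{eq:Besicovitch}
|\nu'-\delta(z)\nu|(B(z,\tau))=o\bigl(\nu(B(z,\tau))\bigr)\qquad\text{as }\tau\to0.
\end{equation}
Taking area measure for $\nu'$ shows that $\nu(B(z,\tau))\gg_z\tau^2$ almost everywhere. Hence, for $\nu$-almost every $z$,
\begin{equation}\label{eq:doubling}
0<\nu(B(z,2\tau))\leq5\,\nu(B(z,\tau))\quad\text{for a sequence of }\tau\to0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Write $x^*\mu_f/\deg x-y^*\mu_g/\deg y=\Delta H$ with $H$ continuous. If $W$ has period $r$, then $(f\times g)^r$ induces a self-map $T$ of the normalization, and $H\circ T-d^rH$ is harmonic, hence constant. After adding a constant to $H$ we have $H\circ T=d^rH$, so $H=0$. Thus the measures are proportional. The preperiodic case follows by pulling back.

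Conversely, suppose that the measures are not mutually singular. Then $W$ contains the graph of a univalent map $v$ on a plane disc such that $v^*\mu_g$ is not singular to $\mu_f$. Choose $z$ satisfying \eqref{eq:Besicovitch} and \eqref{eq:doubling} for $\nu=\mu_f$ and $\nu'=v^*\mu_g$, with $\delta(z)>0$. Let $\tau_k\to0$ be as in \eqref{eq:doubling}. Apply Corollary~\ref{cor:common graph} to $u_k(w)=z+\tau_kw$, $v_k=v\circ u_k$ and $\delta_k=\delta(z)$.

Here $m_k\to\infty$ and $m_k'-m_k$ is bounded, so we may assume that $m_k'-m_k=e$ is constant. The irreducible curves $(f^{m_k}\times g^{m_k+e})(W)$ contain a common graph, so they all equal one curve $W'$. If $e\geq0$, then $(f\times g)^{m_k}(W)$ is a component of $(\mathrm{id}\times g^e)^{-1}(W')$. If $e<0$, it equals $(\mathrm{id}\times g^{-e})(W')$. In both cases there are finitely many possibilities, so $W$ is preperiodic.
\end{proof}

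Call a measure \emph{rectifiable} if it is absolutely continuous with respect to length on a countable union of real analytic arcs. The next lemma also follows from work of Zdunik \cite{Zdunik}.

\begin{lemma}\label{lem:rectifiable}
The measure $\mu_f$ is singular to every rectifiable measure.
\end{lemma}
\begin{proof}
Otherwise there is a univalent map $u$ such that $u^*\mu$ is not singular to the length measure $\nu$ on $\mathbb{R}$. Choose $z\in\mathbb{R}$ satisfying \eqref{eq:Besicovitch} for $\nu'=u^*\mu$, with $\delta(z)>0$. As $\tau\to0$, the rescalings of $w\mapsto u(z+\tau w)$ accumulate at some $\Phi\in\cF_f(3)$ for which $\Phi^*\mu$ is a multiple of $\nu$. This measure is invariant under real translations, contrary to Lemma~\ref{lem:compact}(b).
\end{proof}

\section{Structure of preperiodic subvarieties}\label{sec:structure}

From now on all rational maps that we iterate are disintegrated of degree $d$. A curve in $(\bP^1)^2$ is \emph{non-trivial} if it is irreducible and dominates both factors. The following result goes back to Medvedev and Scanlon \cite{MS}; in this form it is \cite[Theorem~1.3]{GNY18}.

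\begin{theorem}\label{thm:MS}
Every preperiodic subvariety of $(\bP^1)^n$ is a component of an intersection of hypersurfaces of the following forms:
\begin{itemize}
\item[(a)] $x_i=\zeta$, where $\zeta$ is preperiodic under $f_i$;
\item[(b)] $(x_i,x_j)\in W$, where $i\neq j$ and $W$ is a non-trivial preperiodic curve of $f_i\times f_j$.
\end{itemize}
\end{theorem}

We say that a point on such a hypersurface satisfies a \emph{relation}, with \emph{support} $\{i\}$ in case (a) and $\{i,j\}$ in case (b).

\begin{cor}\label{cor:relations}
Every point of $\Pre^{[1]}$ satisfies a relation. Every point of $\Pre^{[2]}$ satisfies either two relations with disjoint supports, or two relations with supports $\{i,l\}$ and $\{j,l\}$, where $i,j,l$ are distinct.
\end{cor}
\begin{proof}
The first assertion is clear. A preperiodic subvariety $V$ of codimension $2$ lies on two distinct hypersurfaces as above. If their supports are not as stated, then both lie in one pair $\{i,j\}$. The projection of $V$ to these two coordinates is then a point, and it is preperiodic because $V$ is. This gives relations with supports $\{i\}$ and $\{j\}$.
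\end{proof}

\begin{definition}
Let $X$ be a smooth irreducible projective curve. Morphisms $x_1,\ldots,x_n:X\to\bP^1$, possibly constant, are independent for $f_1,\ldots,f_n$ if, for all $i\neq j$, the image $(x_i,x_j)(X)$ lies in no preperiodic curve of $f_i\times f_j$.
\end{definition}

In particular, a constant $x_i$ is not preperiodic. By Theorem~\ref{thm:singular} and Lemma~\ref{lem:rectifiable}, for independent morphisms
\begin{equation}\label{eq:singular}
\begin{gathered}
\text{the measures }\mu_i:=x_i^*\mu_{f_i}\text{ are pairwise singular,}\\
\text{and singular to all rectifiable measures.}
\end{gathered}
\end{equation}
Note also that the components of $f^a(x)=f^b(y)$ are non-trivial preperiodic curves of $f\times f$.

Next we reduce every relation of type (b) to one of this last form. Much finer information on invariant curves can be found in \cite{MS,Pakovich}.

\begin{proposition}\label{prop:reduction}
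Let $x_1,\ldots,x_n$ be independent, and let $t_k\in X(\Qbar)$ be distinct points whose images satisfy relations with support $\{i,j\}$. After passing to a subsequence and lifting it to a finite cover of $X$, there is a morphism $y:X\to\bP^1$ such that:
\begin{itemize}
\item[(a)] $y(t_k)$ and $x_j(t_k)$ lie in the same grand orbit of $f_j$ for all $k$;
\item[(b)] independence is preserved when $(x_i,f_i)$ is replaced by $(y,f_j)$, and $y$ is constant if and only if $x_i$ is.
\end{itemize}
\end{proposition}
\begin{proof}
Write $f=f_i$ and $g=f_j$, and let $W_k$ be a non-trivial preperiodic curve through $(x_i(t_k),x_j(t_k))$. By Theorem~\ref{thm:singular}, every local branch $v$ of $W_k$ satisfies $v^*\mu_g=\delta_k\mu_f$ for a constant $\delta_k>0$. For each $k$, restrict such a branch to a sufficiently small disc satisfying \eqref{eq:doubling} for $\mu_f$. Corollary~\ref{cor:common graph} shows that, along a subsequence, $(f^{a_k}\times g^{b_k})(W_k)$ is a fixed curve $Z$ for suitable $a_k,b_k\geq0$.

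We are free to replace $Z$ by any $(f^a\times g^b)(Z)$. Since the maps $f^a\times g^b$ commute with $f\times g$, we may assume that $Z$, and hence all these images, are periodic. We may assume further that $Z$ has the least degree over the first factor among these images.

Let $Z'$ be the curve in the cycle of $Z$ with $(f\times g)^{a_k}(Z')=Z$. We may suppose that it does not depend on $k$. Then
$$(\mathrm{id}\times g^{a_k})(Z')\subseteq(f^{a_k}\times\mathrm{id})^{-1}(Z).$$
The right side has no vertical component, and it has the same degree over the first factor as $Z$. By minimality, the inclusion is an equality. The point $(x_i(t_k),g^{b_k}(x_j(t_k)))$ lies in the right side. So there is $y_k$ with $(x_i(t_k),y_k)\in Z'$ and $g^{a_k}(y_k)=g^{b_k}(x_j(t_k))$. Replace $X$ by the normalization of a component of $\{(t,y):(x_i(t),y)\in Z'\}$ containing infinitely many $(t_k,y_k)$. This proves (a).

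Since $Z'$ is non-trivial and periodic, $y$ is constant, or a preperiodic constant, exactly when $x_i$ is. Suppose that $(y,x_l)(X)$ lies in a non-trivial preperiodic curve $W$, where $l\neq i$. Then $(x_i,x_l)(X)$ lies in a component of the composite correspondence $W\circ Z'$. The $m$-th image of $W\circ Z'$ lies in the composite of the $m$-th images of $W$ and $Z'$, and there are only finitely many such composites. So this component is preperiodic, a contradiction. This proves (b).
\end{proof}

\section{Degrees of colliding points}\label{sec:degree}

We say that $x$ and $y$ \emph{collide at level $a$} if $a\geq0$ is the least integer with $f^a(x)=f^a(y)$.

\begin{definition}
A map $f\in\Qbar(z)$ has property {\rm(D)} if for every $\epsilon>0$ there is $c>0$ such that $[\Q(x,y):\Q]\geq c\,d^a$ whenever $x,y\in\bP^1(\Qbar)$ collide at level $a$ and $\hhat_f(x)\geq\epsilon$.
\end{definition}

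\begin{proposition}\label{prop:degree}
Every admissible map has property {\rm(D)}, even without the condition on $\hhat_f(x)$.
\end{proposition}
\begin{proof}
After conjugation, $f$ is defined over a finite extension $E$ of $\Q_p$ containing its critical points, and it has good reduction $\bar f=z^d$ or $C_d$. Let $\mathcal{O}$ be the ring of integers of $E$, $\pi$ a uniformizer, and $q$ the size of the residue field. Let $x,y$ collide at level $a\geq1$. Put $N=[E(x,y):E]$, $x_i=f^i(x)$ and $y_i=f^i(y)$. It suffices to prove that $d^a\ll N$.

Let $\ell$ be the prime dividing $d$. If $\ell\neq p$, it is enough to find an element $\xi$ of the quadratic extension of the residue field of $E(x,y)$ such that
\begin{equation}\label{eq:root}
\xi^{d^a}=1\neq\xi^{d^{a-1}}.
\end{equation}
Indeed, the order of $\xi$ is then a power of $\ell$ larger than $d^{a-1}$. It divides $q^{2m}-1$ for some $m\leq N$, and the $\ell$-part of $q^{2m}-1$ is $O(m)$.

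If $\ell=p$, then $\bar f=z^d$, and we call every residue class \emph{contracting}. If $\ell\neq p$, the contracting classes are $\infty$ and, when $\bar f=z^d$, also $0$. In all cases $\bar f$ permutes the contracting classes in finite cycles and has local degree $d$ at each of them.

\emph{Case 1: $\bar x$ is not contracting.} Then $\ell\neq p$, and no $\bar x_i$ or $\bar y_i$ is contracting. If $\bar f=C_d$, write $\bar x=u+u^{-1}$ and $\bar y=v+v^{-1}$ with $u^{d^a}=v^{d^a}$. If $\bar x_{a-1}\neq\bar y_{a-1}$, then \eqref{eq:root} holds for $\xi=\bar x/\bar y$ when $\bar f=z^d$, and for $\xi=u/v$ when $\bar f=C_d$.

If $\bar x_{a-1}=\bar y_{a-1}$, then $f$ is not injective on this residue disc, so $\bar x_{a-1}$ is a critical point of $\bar f$. This forces $\bar f=C_d$. From
$$C_d'(w+w^{-1})=d\,w^{1-d}(1+w^2+\ldots+w^{2d-2})$$
we see that $w=u^{d^{a-1}}$ satisfies $w^{2d}=1\neq w^2$. So \eqref{eq:root} holds for $\xi=u^2$.

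In the remaining cases $\bar x$ is contracting, and therefore $\bar y=\bar x$. By Hensel's lemma this residue disc contains a periodic point $\zeta$ defined over the maximal unramified subextension of $E(x,y)/E$. Put $\zeta_i=f^i(\zeta)$. In integral coordinates centered at $\zeta_i$ and $\zeta_{i+1}$, the map $f$ is a series $\sum_{j\geq1}b_jT^j$ with $|b_j|\leq1$, and with $|b_j|\leq|\pi|$ for $j<d$. Writing $[\cdot,\cdot]$ for the chordal distance, we get
\begin{equation}\label{eq:contraction}
[x_{i+1},\zeta_{i+1}]\leq\max\{[x_i,\zeta_i]^d,\ |\pi|\,[x_i,\zeta_i]\}.
\end{equation}
The same holds for every point of the disc; in particular $\zeta$ is its only periodic point. Since $[x,\zeta]$ and $[y,\zeta]$ are at most $|\pi|^{1/N}$, for any integer $M\geq1$ we have
\begin{equation}\label{eq:close}
[x_i,\zeta_i],\ [y_i,\zeta_i]\leq|\pi|^M\qquad\text{for }i\geq i_0:=\lceil\log_dN\rceil+M.
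\end{equation}

\emph{Case 2: $\zeta$ is not totally invariant.} By admissibility no $\zeta_i$ is critical. Only finitely many residue discs contain critical points, and each contracting disc contains only one periodic point. So the distance from $\zeta_i$ to the critical points is bounded below in terms of $f$ alone. Now $|b_1|$ is a fixed positive multiple of $\prod_c[\zeta_i,c]$, the product running over the critical points with multiplicity. Hence $|b_1|>|\pi|^M$ for some $M$ depending only on $f$. The series is injective on $|T|<|b_1|$, so \eqref{eq:close} gives $a\leq i_0$, as required.

\emph{Case 3: $\zeta$ is totally invariant.} Move $\zeta$ to $0$ by an element of $\mathrm{PGL}_2(\mathcal{O})$. Then $f(T)=T^dU(T)$ with $U\in\mathcal{O}[[T]]^\times$. We have $|x|=|y|\neq0$, and $x_i/y_i$ has the same reduction as $(x/y)^{d^i}$. Put $r_i=x_i/y_i-1$. Then
\begin{equation}\label{eq:ratio}
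1+r_{i+1}=(1+r_i)^d\,\frac{U(x_i)}{U(y_i)},\qquad\left|\frac{U(x_i)}{U(y_i)}-1\right|\leq|y_i|\,|r_i|.
\end{equation}
Thus $|r_{i+1}|=|d\,r_i|$ whenever $|r_i|$ and $|y_i|$ are less than $|d|$.

If $\ell\neq p$, then $r_a=0\neq r_{a-1}$ forces $|r_{a-1}|=1$. So the reduction of $x/y$ satisfies \eqref{eq:root}.

If $\ell=p$, then $x/y$ reduces to $1$, so $|r_0|\leq|\pi|^{1/N}$. Moreover $\bar U$ is a series in $T^d$, and \eqref{eq:ratio} gives $|r_{i+1}|\leq\max\{|r_i|^d,|\pi r_i|\}$. Choose $M$ with $|\pi|^M<|d|$. Then $|r_i|$ and $|y_i|$ are less than $|d|$ for $i\geq i_0$, and again $a\leq i_0$.
\end{proof}

\begin{example}\label{ex:quadratic}
Let $f(z)=z^2+c$, where $c\in\Qbar$, $c\neq-2$ and $0$ is not periodic. Then \emph{$f$ is admissible unless $1+2/c$ is a unit congruent to $1$ modulo $8$.} Indeed, suppose that condition (ii) of Definition~\ref{def:admissible} fails. There is no place where $c\equiv0$, so $1/c$ is an algebraic integer. There is no place where $c\equiv-2$, so $1+2/c$ is a unit. Finally, $f$ is conjugate to $z^2+\lambda z$ with $\lambda^2-2\lambda+4c=0$. If $|4c|<1$ at a place above $2$, this conjugate reduces to $z^2$. So $4$ divides $1/c$.

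For $c\in\Q$ the exception never occurs, and $0$ is periodic only for $c=0$ and $c=-1$. Thus Corollary~\ref{cor:quadratic} is a special case of the main theorems.
\end{example}

\begin{example}\label{ex:density}
Let $d$ be a prime power and $p\nmid d$ a prime. Let $f\in\Q(z)$ have degree $d$ and be congruent, coefficient by coefficient, to $(z^d+pz)/(1+pz^{d-1})$ modulo $p^2$. The critical points of $f$ lie in the residue discs of $0$ and $\infty$. The only periodic point in each of these discs is a fixed point with multiplier congruent to $p$ modulo $p^2$. So $f$ has no periodic critical point, and it is admissible if it is disintegrated. The maps that are not disintegrated lie in a proper subvariety of the space of maps. Hence a positive proportion of the maps of degree $d$ over $\Q$, ordered by height, are admissible.
\end{example}

\section{Distribution of collisions on a curve}\label{sec:collisions}

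A disintegrated map has at most one exceptional point, that is, a point with finite backward orbit. When there is one, we place it at $\infty$, so that the map is a polynomial. For a polynomial $f$ let $G_f=\lim d^{-m}\log^+|f^m|$. Then $\Delta G_f=\mu_f$ on $\C$, and $G_f=\log|\beta|$ near $\infty$, where $\beta$ is a B\"ottcher coordinate: $\beta\circ f=\beta^d$.

We need a classical comparison principle.

\begin{lemma}\label{lem:comparison}
If $s\leq p$ are subharmonic and $p$ is continuous, then $\Delta s\leq\Delta p$ on the set $\{s=p\}$.
\end{lemma}
\begin{proof}
If $s(z)=p(z)$, Jensen's formula gives
$$\int_0^r\Delta s(B(z,\tau))\frac{d\tau}\tau\leq\int_0^r\Delta p(B(z,\tau))\frac{d\tau}\tau<\infty$$
for all small $r$. So $\Delta s(B(z,\tau))\leq\Delta p(B(z,\tau))$ for arbitrarily small $\tau$. Now differentiate with respect to $\Delta s+\Delta p$.
\end{proof}

Let $x,y:X\to\bP^1$ be independent for $f,f$ and not both constant. The set
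$$E_a=\{t\in X(\C):f^a(x(t))=f^a(y(t))\}$$
has $O(d^a)$ elements. If $f$ is a polynomial, let $\Omega$ be the open set on which both $x$ and $y$ lie in the basin of $\infty$. Otherwise let $\Omega=\emptyset$.

\begin{proposition}\label{prop:collisions}
Let $a_k\to\infty$ and $S_k\subseteq E_{a_k}$, and suppose that $d^{-a_k}\sum_{t\in S_k}\delta_t$ converges to a measure $\nu$.
\begin{itemize}
\item[(a)] On $X\setminus\Omega$ we have $\nu\leq x^*\mu_f+y^*\mu_f$.
\item[(b)] Near each point of $\Omega\cap\supp\nu$ there is a non-constant meromorphic function $\theta$ with the following properties away from the poles of $x$ and $y$: $\log|\theta|$ is a positive multiple of $G_f\circ x-G_f\circ y$, and $\theta^{d^a}=1$ on $E_a$ for every $a$. In particular $\nu|_\Omega$ is rectifiable.
\end{itemize}
\end{proposition}
\begin{proof}
For (b), take $\theta=\beta(f^m\circ x)/\beta(f^m\circ y)$ with $m$ large. The two properties are clear. Since collisions accumulate at the given point, a constant $\theta$ would satisfy $\theta^{d^a}=1$ for some $a$. Then $f^{m+a}\circ x=f^{m+a}\circ y$, contrary to independence. Locally, $\nu$ is thus at most the pullback by $\theta$ of Haar measure on the unit circle.

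For (a), work on a disc in $X$ on which $x,y$ have holomorphic lifts $\tilde x,\tilde y$ to $\C^2\setminus\{0\}$. Let $F$ be a homogeneous lift of $f$, and put
$$s_k=d^{-a_k}\log|F^{a_k}(\tilde x)\wedge F^{a_k}(\tilde y)|,\qquad p_k=d^{-a_k}\log\bigl(|F^{a_k}(\tilde x)|\,|F^{a_k}(\tilde y)|\bigr).$$
These functions are subharmonic and $s_k\leq p_k$. The $p_k$ converge locally uniformly to a function $p$ with $\Delta p=x^*\mu_f+y^*\mu_f$. Along a subsequence, $s_k$ converges either in $L^1_{\mathrm{loc}}$ to a subharmonic $s\leq p$ with $\nu\leq\Delta s$, or locally uniformly to $s=-\infty$. By Lemma~\ref{lem:comparison}, $\nu\leq\Delta p$ on $\{s=p\}$. It remains to show that $U\cap\supp\nu\subseteq\Omega$, where $U$ is the open set $\{s<p\}$.

By Hartogs' lemma, on each compact subset of $U$ there is $c>0$ such that the chordal distance between $f^{a_k}\circ x$ and $f^{a_k}\circ y$ is at most $\exp(-c\,d^{a_k})$ for large $k$. The spherical derivatives of these maps are $O(M^{a_k})$ for some $M$. Let $\omega$ be the Fubini--Study form of mass $1$. Stokes' formula, applied to the geodesic homotopy between the two maps, shows that $(f^{a_k}\circ x)^*\omega-(f^{a_k}\circ y)^*\omega\to0$ as distributions on $U$. Dividing by $d^{a_k}$, we get $x^*\mu_f=y^*\mu_f$ on $U$. By \eqref{eq:singular}, both measures vanish on $U$.

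Let $B\subset U$ be a closed disc centered at a point of $\supp\nu$. It meets some $E_a$. Each of $x,y$ that is non-constant maps $B$ into the Fatou set. If one of them is constant, it collides with a point of the Fatou set, so it lies there too. By Sullivan's theorem, $f^m(x(B))$ and $f^m(y(B))$ lie in one periodic Fatou component for some $m$. Let $r$ be its period.

Suppose that this component is not superattracting. After increasing $m$, both images lie in a linearization disc, an attracting petal or a rotation domain. All iterates of $f$ are injective there. So $E_a\cap B\subseteq E_m$ for all $a$, which is impossible since $B$ is centered on $\supp\nu$.

The component is therefore superattracting, and a local coordinate $\beta_0$ conjugates $f^r$ to $w\mapsto w^e$. For suitable $m$, the function $\theta_0=\beta_0(f^m\circ x)/\beta_0(f^m\circ y)$ is meromorphic near $B$. Outside a fixed finite set, every point of $E_a\cap B$ satisfies $\theta_0^{e^{\lceil a/r\rceil}}=1$. As in (b), $\theta_0$ is non-constant. So $E_a\cap B$ has $O(e^{a/r})$ elements, which forces $e=d^r$. The cycle then consists of exceptional points, and so $B\subset\Omega$.
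\end{proof}

To exploit part (b), we need the following independence statement.

\begin{proposition}\label{prop:Green}
Let $x_1,\ldots,x_m$ be non-constant and independent for polynomials $f_1,\ldots,f_m$, and put $G_i=G_{f_i}\circ x_i$. Then no non-trivial real linear combination of the $G_i$ is constant on a non-empty open subset of $\{\min_iG_i>0\}$.
\end{proposition}
\begin{proof}
Suppose otherwise. After discarding indices, $\sum_i\kappa_iG_i$ is constant (away from the poles) on a component $\Omega_0$ of $\{\min_iG_i>0\}$, and all $\kappa_i\neq0$.

Let $\gamma$ be a Green function of $\Omega_0$, extended by zero. By the maximum principle there is $C$ such that $\gamma\leq C\min_iG_i$ outside a small disc about the pole of $\gamma$. Since $\min_iG_i=0$ on $\partial\Omega_0$, the function $\gamma$ is continuous and subharmonic away from its pole. There $\lambda:=\Delta\gamma$ has no atoms, and by the minimum principle its support is all of $\partial\Omega_0$.

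Choose $t_0\in\partial\Omega_0$ for which $I=\{i:G_i(t_0)=0\}$ is minimal. The same set $I$ occurs at all nearby boundary points, so we may assume that $t_0$ is not a pole of any $x_i$. Let $B$ be a small disc about $t_0$. Then $\lambda(B)>0$, and Lemma~\ref{lem:comparison} gives $\lambda\leq C\mu_i$ on $B$ for each $i\in I$. By \eqref{eq:singular}, $I$ has a single element $i$.

The other $G_j$ are harmonic on $B$. So the linear relation shows that $G_i$ agrees on $\Omega_0\cap B$ with a function $H$ that is harmonic on $B$. It is non-constant and vanishes on $\partial\Omega_0\cap B$. We have $\gamma\leq C\max\{H,0\}$ on $B$, so Lemma~\ref{lem:comparison} gives $\lambda\leq C\Delta\max\{H,0\}$ on $B$. Thus $\lambda|_B$ is rectifiable, non-zero and at most $C\mu_i$. This contradicts \eqref{eq:singular}.
\end{proof}

\section{Proof of Theorem~\ref{thm:BH}}\label{sec:BH}

In this section and the next, \emph{we assume only that the maps $f_i$ have property} (D). By Proposition~\ref{prop:degree}, this covers admissible maps. We shall often use the standard inequality
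\begin{equation}\label{eq:heights}
\hhat_g(y(t))\ll\hhat_f(x(t))+1\qquad(t\in X(\Qbar)),
\end{equation}
valid for morphisms $x,y:X\to\bP^1$ with $x$ non-constant.

\begin{proposition}\label{prop:types}
Let $x,y:X\to\bP^1$ be independent for $f,f$, with everything defined over a number field $K$. Let $t_k\in X(\Qbar)$ be distinct points such that $x(t_k)$ and $y(t_k)$ lie in the same grand orbit. After passing to a subsequence and possibly exchanging $x$ and $y$, one of the following holds.
\begin{itemize}
\item[(S)] $x$ is non-constant and $\hhat_f(x(t_k))\to0$.
\item[(C)] $f^{a_k+e}(x(t_k))=f^{a_k}(y(t_k))$, where $e\geq0$ is fixed, $a_k\to\infty$, and $[K(t_k):K]\gg d^{a_k}$.
\item[(O)] $x$ is a constant $\alpha$ and $f^{a_k+e_k}(\alpha)=f^{a_k}(y(t_k))$, where $e_k\to\infty$ and $[K(t_k):K]\gg d^{a_k}$.
\end{itemize}
The height of $t_k$ is bounded in cases {\rm(S)} and {\rm(C)}, and tends to infinity in case {\rm(O)}.
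\end{proposition}
\begin{proof}
By independence, $x$ and $y$ are not both constant, and a constant one has positive canonical height. We may assume that $f^{e_k}(x(t_k))$ and $y(t_k)$ collide at some level $a_k$, with $e_k\geq0$. Then
\begin{equation}\label{eq:height ratio}
\hhat_f(y(t_k))=d^{e_k}\hhat_f(x(t_k)).
\end{equation}
If (S) holds for no subsequence, then $\hhat_f(x(t_k))$ is eventually bounded away from zero, and (D) gives $[K(t_k):K]\gg d^{a_k}$. If $e_k$ is constant along a subsequence, then $a_k\to\infty$, since each equation $f^{a+e}\circ x=f^a\circ y$ has finitely many solutions. This is (C). If $e_k\to\infty$, then $x$ is constant by \eqref{eq:heights} and \eqref{eq:height ratio}. This is (O).

The assertion on heights is clear in cases (S) and (O). In case (C), replace $x$ by $f^e\circ x$; by symmetry we may assume that $x$ is non-constant. Let $P(x,y)$ be a bihomogeneous equation over $K$ for the curve $(x,y)(X)$. Let $Q_a=F^a(x)\wedge F^a(y)$, where $F$ is a homogeneous lift of $f$ over $K$. Then $Q_a$ has bidegree $(d^a,d^a)$ and height $O(d^a)$.

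By independence, the resultant $R_a$ of $P$ and $Q_a$ with respect to $y$ is non-zero. Its Sylvester matrix has $d^a$ rows formed from $P$ and $O(1)$ rows formed from $Q_a$. Hence $R_a$ has degree and height $O(d^a)$, and the sum of the heights of its roots is $O(d^a)$. The root $x(t_k)$ of $R_{a_k}$ has $\gg d^{a_k}$ conjugates over $K$, so its height is bounded.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:BH}]
Replace $X$ by its normalization. The coordinates $x_1,\ldots,x_n$ are independent and non-constant. Suppose that $t_k$ are distinct points over $\Pre^{[1]}$ whose heights tend to infinity. By Corollary~\ref{cor:relations}, we may assume that they satisfy relations with a fixed support. By \eqref{eq:heights}, this support has two elements. Apply Proposition~\ref{prop:reduction} and then Proposition~\ref{prop:types}. Case (O) is excluded because none of the morphisms is constant. So the heights are bounded along a subsequence, a contradiction.
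\end{proof}

\section{Proof of Theorem~\ref{thm:ZP}}\label{sec:ZP}

We use the following known results, for maps defined over a number field $K$.
\begin{itemize}
\item[(E1)] If $z_k\in\bP^1(\Qbar)$ are distinct and $\hhat_f(z_k)\to0$, then their Galois orbits over $K$ equidistribute to $\mu_f$ \cite{BR,FRL}.
\item[(E2)] The measures $d^{-a}(f^a)^*\delta_z$ converge to $\mu_f$ as $a\to\infty$, uniformly for $z$ in a compact set containing no exceptional point \cite{Lyubich}.
\item[(E3)] An irreducible curve in $(\bP^1)^2$ containing infinitely many points of a forward orbit of $f\times g$ is periodic.
\end{itemize}
Statement (E3) is a case of the dynamical Mordell--Lang conjecture. It is due to Xie \cite{Xie} for polynomials, to Benedetto, Ghioca, Kurlberg and Tucker \cite{BGKT} when $f=g$ satisfies condition (iii) of Definition~\ref{def:admissible}, and to Y.~Zhang \cite{Zhang} in general. We need it only when two coordinates are constant on $X$.

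Replace $X$ by its normalization, and suppose that there are infinitely many distinct points $t_k$ over $\Pre^{[2]}$. By Corollary~\ref{cor:relations} and Proposition~\ref{prop:reduction}, we may assume that the $x_i$ are independent and that we are in one of two situations.
\begin{itemize}
\item[(I)] There are two relations with disjoint supports. Each says either that $x_i(t_k)$ is preperiodic for all $k$, or that $f_i=f_j$ and that $x_i(t_k)$ and $x_j(t_k)$ lie in one grand orbit for all $k$.
\item[(II)] We have $f_1=f_2=f_3$, and $x_1(t_k),x_2(t_k),x_3(t_k)$ lie in one grand orbit for all $k$. We regard this as three relations, with supports $\{1,2\}$, $\{1,3\}$ and $\{2,3\}$.
\end{itemize}
In both situations, \emph{every index is missing from the support of some relation}.

Let $K$ be a number field of definition for the curve, the morphisms and the maps. By Proposition~\ref{prop:types}, we may assume that each relation has type (S), (C) or (O); a relation with support $\{i\}$ has type (S). Let $S_k\subset X(\C)$ be the Galois orbit of $t_k$ over $K$. We may assume that the uniform probability measures on the $S_k$ converge to a measure $\rho$. By the assertion on heights in Proposition~\ref{prop:types}, either no relation has type (O) or all of them do.

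\subsection{Bounded height}
Suppose that no relation has type (O). For a relation of type (S), (E1) gives $(x_i)_*\rho=\mu_{f_i}$, and hence $\rho\leq\mu_i$, for some $i$ in the support. For a relation of type (C) with support $\{i,j\}$, we have $\#S_k\asymp d^{a_k}$. So Proposition~\ref{prop:collisions}, for the pair $f_i^e\circ x_i$ and $x_j$, applies to a positive multiple of $\rho$. Thus $\rho$ is rectifiable on the corresponding set $\Omega$, and absolutely continuous with respect to $\mu_i+\mu_j$ outside it.

Since each index is missing from some support, \eqref{eq:singular} shows that $\rho$ is singular to every $\mu_i$. Therefore all the relations have type (C), and $\rho$ is rectifiable and carried by each of the sets $\Omega$.

Consider the two relations in situation (I), or those with supports $\{1,3\}$ and $\{2,3\}$ in situation (II). Let $a_k,a_k'$ be their levels and $\Omega,\Omega'$ their open sets, and put $N_k=d^{\max\{a_k,a_k'\}}$. Then $\#S_k\gg N_k$. Choose $t_0\in\Omega\cap\Omega'\cap\supp\rho$, and let $\theta_1,\theta_2$ be the two functions given by Proposition~\ref{prop:collisions}(b). As $\rho$ has no atoms, we may move $t_0$ so that it is not a pole of any $x_i$ and so that $\theta_1$ and $\theta_2$ are locally injective at $t_0$. Both have modulus $1$ there. Write
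$$\theta_1=\exp(2\pi\sqrt{-1}\,w),\qquad\theta_2=\exp(2\pi\sqrt{-1}\,\eta(w)),$$
where $w$ is a local coordinate and $\eta$ is holomorphic and non-constant.

Every neighborhood of $t_0$, or of a nearby point of $\supp\rho$, contains $\gg N_k$ points of $S_k$ for large $k$. At these points $(w,\eta(w))\in N_k^{-1}\mathbb{Z}^2$. In particular $\eta$ is real on the real axis. If $\eta''$ were not identically zero, it would be non-zero near some point of $\supp\rho$. But by Jarn\'{\i}k's theorem \cite{Jarnik}, a fixed strictly convex arc contains only $O(N^{2/3})$ points of $N^{-1}\mathbb{Z}^2$. Hence $\eta$ is affine with real coefficients, and
$$\log|\theta_2|=\kappa\log|\theta_1|\qquad\text{for some real }\kappa\neq0.$$

This is a linear relation among the functions $G_{f_i}\circ x_i$ near $t_0$. In situation (I) all four coefficients are non-zero. In situation (II) those of the indices $1$ and $2$ are non-zero. The two morphisms in the support of a relation are never both constant, so some non-constant $x_i$ occurs with a non-zero coefficient. This contradicts Proposition~\ref{prop:Green}.

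\subsection{Unbounded height}
Suppose that all the relations have type (O). Each support then contains exactly one constant morphism, which is impossible in situation (II). So we have non-constant morphisms $x,y$, independent for two maps $f,g$, and non-preperiodic constants $\alpha,\alpha'$, such that
$$f^{a_k}(x(t))=f^{a_k+e_k}(\alpha),\qquad g^{a_k'}(y(t))=g^{a_k'+e_k'}(\alpha')\qquad(t\in S_k).$$
Here $e_k,e_k'\to\infty$ and $\#S_k\asymp d^{a_k}\asymp d^{a_k'}$. By \eqref{eq:heights} and \eqref{eq:height ratio}, $e_k-e_k'$ is bounded, and we may assume that it is constant.

Suppose first that $\#S_k$ is bounded along a subsequence. There $a_k,a_k'\leq a$ for some $a$, and the curve $(f^a\circ x,g^a\circ y)(X)$ contains infinitely many points of one forward orbit of $f\times g$. By (E3) it is periodic, contrary to independence.

So $\#S_k\to\infty$, and hence $a_k,a_k'\to\infty$. Say that $\alpha$ \emph{escapes} if $f$ is a polynomial and $G_f(\alpha)>0$. If $\alpha$ does not escape, (E2) shows that $x_*\rho\leq C\mu_f$ for some $C$, so $\rho\leq Cx^*\mu_f$. If $\alpha$ escapes, then $G_f\circ x=d^{e_k}G_f(\alpha)$ on $S_k$, so $\rho$ is carried by the poles of $x$. The same alternative holds for $\alpha'$. The measures $x^*\mu_f$ and $y^*\mu_g$ are mutually singular and have no atoms. Therefore both points escape, and $\rho$ has an atom at a common pole $t_0$ of $x$ and $y$.

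Using B\"ottcher coordinates, choose a local coordinate $w$ centered at $t_0$ such that
$$G_f\circ x=-m\log|w|,\qquad G_g\circ y=-m'\log|w|+\operatorname{Re}\eta(w),$$
where $m,m'>0$ and $\eta$ is holomorphic. By Proposition~\ref{prop:Green}, $\eta$ is non-constant. The number of points of $S_k$ in this chart tends to infinity. They lie on one circle $|w|=r_k$, with $r_k\to0$, and $\operatorname{Re}\eta$ takes the same value at all of them. But if $\eta-\eta(0)$ vanishes to order $j$ at $0$, then $\operatorname{Re}\eta$ has exactly $2j$ critical points on every small circle, so it takes no value more than $2j$ times there. This contradiction proves Theorem~\ref{thm:ZP}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:Lang}]
We may assume that $A$ and $A'$ are the grand orbits of points $\alpha$ and $\alpha'$. Let $W$ be a non-trivial curve that is not preperiodic. Let $\gamma$ be a maximal subtuple of $(\alpha,\alpha')$, possibly empty, that lies in no proper preperiodic subvariety. By Theorem~\ref{thm:MS}, the curve $\{\gamma\}\times W$ lies in no proper preperiodic subvariety either.

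If $(x,y)\in A\times A'$, then each of $x$ and $y$ is preperiodic or is joined to an entry of $\gamma$ by a non-trivial preperiodic curve. These two conditions define a variety of codimension $2$ that is finite over the coordinates of $\gamma$. Its components are preperiodic, by the argument at the end of the proof of Proposition~\ref{prop:reduction}. So $(\gamma,x,y)\in\Pre^{[2]}$, and Theorem~\ref{thm:ZP} shows that $W\cap(A\times A')$ is finite.
\end{proof}

\section{More general dynamical systems}\label{sec:general}

Let $f\in\Qbar(z)$ be any disintegrated map of degree $d\geq2$. By Sections~\ref{sec:BH} and~\ref{sec:ZP}, to prove Theorem~\ref{thm:general} it suffices to deduce property (D) from Conjecture~\ref{conj:Vojta}. Call a component of $f^j(x)=f^j(y)$ a \emph{curve of level $j$} if it is not contained in $f^{j-1}(x)=f^{j-1}(y)$. The following lemma is unconditional.

\begin{lemma}\label{lem:genus}
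For all large $j$, every curve of level $j$ has geometric genus at least $2$.
\end{lemma}
\begin{proof}
Fix five disjoint discs centered on $J_f$, each of $\mu_f$-measure at most $1/2$. Let $W$ be the normalization of a curve of some level. Then $x^*\mu_f=y^*\mu_f$ on $W$. Suppose that $W$ has genus at most $1$, and let $m$ be the degree of $x$. The total ramification of $x$ is at most $2m$, so over one of the five discs, say $B$, it is less than $m/2$.

A component of $x^{-1}(B)$ of degree $e\geq2$ carries ramification at least $e-1\geq e/2$. Hence some component has degree $1$. It gives a holomorphic map $\sigma:B\to\bP^1$ with $\sigma^*\mu_f=\mu_f$, whose graph lies in the curve. Infinitely many curves of genus at most $1$ would give infinitely many such maps on one disc. By Lemma~\ref{lem:compact}(a) and Theorem~\ref{thm:Levin}, this is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
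Fix $j$ as in Lemma~\ref{lem:genus}, and let $K$ be a number field over which $f$ and the curves of level $j$ are defined. Let $x,y$ collide at level $a\geq j$, with $\hhat_f(x)\geq\epsilon$, and put $D=[\Q(x,y):\Q]$. The point $P=(f^{a-j}(x),f^{a-j}(y))$ lies on a curve of level $j$, and its coordinates have canonical height $d^{a-j}\hhat_f(x)$. If $a$ is large in terms of $\epsilon$, then $P$ is not one of the finitely many singular points of these curves. Conjecture~\ref{conj:Vojta} then gives
$$d^{a-j}\hhat_f(x)\ll1+\log\rd K(x,y).$$

Mahler's bound for the discriminant of a polynomial gives $\log\rd\Q(x)\leq2Dh(x)+\log D$, and likewise for $y$. The root discriminant of a compositum is at most the product of the root discriminants. Since $\hhat_f(y)=\hhat_f(x)$, we conclude that
$$d^a\,\hhat_f(x)\ll D\bigl(1+\hhat_f(x)\bigr).$$
As $\hhat_f(x)\geq\epsilon$, this is property (D).
\end{proof}

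\begin{remark}
Our method is confined to curves. There a single collision of level $a$ has $O(d^a)$ solutions, so property (D) makes each Galois orbit a positive proportion of them. In higher dimension one would need a lower bound for the degree of a point satisfying several collisions at once, and Proposition~\ref{prop:degree} does not provide a strong enough one.
\end{remark}

\end{document}
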